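\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathsf Q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Universality of flat JT gravity\\ for random lattice disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

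\begin{abstract}
We prove that Ferrari's random flat quadrangulations and flat triangulations, taken at criticality with a long straight base, converge conformally to flat Jackiw--Teitelboim (JT) gravity. The same holds whenever the sides of the disk are weighted by a centered, isotropic, finitely supported law on the primitive vectors of a lattice. Convergence was previously known for one model, with continuous side lengths, by a theorem of Ang, which we use to identify the universal limit.

The proof rests on an exact solution of all these models: their partition functions are the Wiener--Hopf factors of a planar random walk. This also solves Ferrari's problem of enumeration by perimeter. For instance, the number of flat quadrangulations with even perimeter $n$ is asymptotic to $8\pi e^{4\mathsf G(n-1)/\pi}/(n^3\log^2n)$, where $\mathsf G$ is Catalan's constant.
\end{abstract}

\tableofcontents

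\section{Introduction}

A \emph{flat quadrangulation} is a closed disk glued from unit squares so that four squares meet at each interior vertex. A \emph{flat triangulation} is glued from equilateral triangles, six at each interior vertex. There is no condition at boundary vertices. These disks can be laid out in the plane, possibly with overlaps.

Ferrari \cite{ferrari-jt,ferrari-lattice} proposed such disks as a lattice definition of flat JT gravity, and conjectured that their continuum limit does not depend on the lattice. With one straight boundary segment, the candidate limit is the half-disk $\D_+=\{|z|<1,\ \Im z>0\}$ with the metric
\begin{equation}\label{eq-jt}
\frac{\bigl|\exp\sum_{n\ge1}\xi_nz^n/\sqrt n\,\bigr|^2}{|1-z^2|}\,|dz|^2,
\qquad \xi_n\text{ i.i.d.\ real }N(0,1),
\end{equation}
scaled so that its base $[-1,1]$ has length one. We call this surface $\cS$. Ang \cite{ang} proved that $\cS$ is the conformal scaling limit of Boltzmann rectilinear disks, whose side lengths are continuous, and left the lattice models open. Even the enumeration of flat quadrangulations was an open problem \cite[Section~1]{budd}.

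Theorem~\ref{thm-main} proves convergence to $\cS$ for flat quadrangulations, flat triangulations, and an infinite family of other lattice models. Theorem~\ref{thm-count} enumerates them by perimeter. Along the way we show that $\cS$ can be built by recursively gluing the regions under independent Cauchy excursions.

\subsection{Boltzmann lattice disks and their scaling limit}

By a \emph{disk} we mean an oriented closed topological disk $P$ with a flat metric, a finite set of boundary \emph{vertices}, and a \emph{developing map} $F:P\to\C$ which is an orientation-preserving local isometry in the interior. The \emph{sides} between consecutive vertices are straight, and the angles at the vertices may take any value in $(0,\infty)$. We regard $F$ as defined up to translation, so each side, oriented clockwise, is a vector in $\C$.

A \emph{based disk} has one distinguished side, its \emph{base}, which we orient counterclockwise instead. Thus $P$ lies to the left of its base, and the base vector $b(P)$ is the sum of the other sides. Let $N(P)$ be the number of these other sides. We also allow the \emph{trivial} based disk, in which a single side coincides with the base.

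A nontrivial based disk has a unique conformal parametrization by $\D_+$ in which the base is $[-1,1]$ and its midpoint is $0$. We write its metric in these coordinates as $e^{2\sigma_P}|dz|^2$, and define $\sigma_\cS$ in the same way.

A \emph{step law} is a probability measure $\mu$ on $\C$ with mean zero and covariance $\nu\,\mathrm{Id}$, $\nu>0$, whose support is finite, generates a lattice $\Lambda$, and consists of primitive vectors of $\Lambda$. Let $|\Lambda|$ be the covolume, and put
\[
p_n=\mu^{*n},\qquad \ell(u)=\sum_{n\ge1}\frac{p_n(0)}nu^n,\qquad
t_*=e^{\ell(1)},\qquad \kappa=\frac{|\Lambda|}{2\pi\nu}.
\]
Give a based disk the weight $w_t(P)=\prod_s t\mu(s)$, where $s$ runs over the sides other than the base. Let $Z_t(b)$ be the total weight of the disks with base $b\in\Lambda\setminus\{0\}$. We omit the subscript when $t=t_*$. We will see that $Z(b)\asymp|b|^{-2}$ as $|b|\to\infty$. The \emph{Boltzmann lattice disk} with base $b$ has law $\Q_b=w/Z(b)$.

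\begin{theorem}\label{thm-main}
Let $\mu$ be any step law and let $P_b\sim\Q_b$. As $|b|\to\infty$ in $\Lambda$,
\[
\sigma_{P_b}-\log|b|\ \Longrightarrow\ \sigma_\cS
\]
for the topology of locally uniform convergence on $\D_+\cup(-1,1)$.
\end{theorem}

Suppose that $\mu$ is uniform on the fourth or sixth roots of unity and that $b\ge2$ is an integer. Pulling back the grid by $F$ shows that the disks of positive weight are exactly the flat quadrangulations or triangulations with a marked straight boundary segment of length $b$. Their weight depends only on the perimeter. So Theorem~\ref{thm-main} proves Ferrari's universality conjecture for squares and triangles, in the based Boltzmann formulation of \cite{ang}. We do not treat hexagonal tilings or the scaling limit at fixed perimeter.

The conditions on the mean and covariance are only normalizations. Positive weights on a finite set with $0$ in the interior of its convex hull can be centered by an exponential tilt, which multiplies the weights of all disks with base $b$ by the same factor. They can then be made isotropic by a linear map.

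For the enumeration, let $\Phi_n$ be the sum of $\prod_s\mu(s)$ over all disks with $n$ sides and no base.

\begin{theorem}\label{thm-count}
Let $\mu$ be a step law.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $n\ge3$, we have $\Phi_n=-(n-1)^{-2}\,[u^n]\,e^{-(n-1)\ell(u)}$.
\item If $\mu$ is symmetric and its random walk has period $d\in\{1,2\}$, then along multiples of $d$,
\[
\Phi_n\sim\frac{d\,t_*^{1-n}}{\kappa\,n^3\log^2n}.
\]
\item As $|b|\to\infty$, we have $N(P_b)\,|b|^{-2}\log|b|\Longrightarrow\pi/(2|\Lambda|\cE)$, where $\cE$ is a standard exponential variable.
\end{enumerate}
\end{theorem}

For squares, the numbers $4^n\Phi_n$ with $n=4,6,8,\dots$ are $1,2,7,32,172,\dots$. For triangles, the numbers $6^n\Phi_n$ with $n=3,4,5,\dots$ are $2,3,6,15,\dots$. Since $\ell(1)$ is the average of $-\log(1-\hat\mu)$ over the dual torus, the growth constants $4/t_*=e^{4\mathsf G/\pi}\approx3.21$ and $6/t_*\approx5.03$ are those of spanning trees on the two lattices. Parts (b) and (c) give the exponent $-3$ and the boundary scaling exponent $2$ predicted in \cite[Conjectures~4.1--4.2]{ferrari-lattice}, and show that both come with logarithmic corrections.

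\subsection{Beam explorations and a convergence criterion}

An \emph{exploration} of a based disk cuts it along finitely many straight chords into a \emph{core} and \emph{children}. The core contains the base, and $F$ is injective on it. Each child is attached to the core along one chord, which becomes its base. We number the children by decreasing base length, breaking ties by their order along the boundary, and explore them in turn.

The cores $\Omega_a$ are then indexed by finite words $a$ of positive integers. The \emph{outline} $\Gamma_a$ is the developed image of the boundary of $\Omega_a$ minus its open base. It is a simple arc from the start of that base to its end.

\begin{definition}
The \emph{exploration data} are the outlines $(\Gamma_a)$, with the original base starting at $0$ and with an isolated cemetery value wherever $\Omega_a$ is undefined. We compare arcs by the uniform distance, minimized over increasing parametrizations, and use the product topology. The \emph{depth-$k$ data} $X_k$ consist of the outlines for words of length less than $k$ and the bases for words of length $k$.
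\end{definition}

The standard symmetric Cauchy bridge from $0$ to $0$ on $[0,1]$ almost surely approaches its infimum at a unique time, and is continuous there; see \cite{ub}. Its cyclic shift at that time is the \emph{Cauchy excursion}. Complete the graph of the excursion by a vertical segment at each jump. This arc and the base $[0,1]$ bound a Jordan domain. On the outer side of each open jump segment, glue an independent copy of this domain, rotated and scaled so that the segment is its base. Repeat indefinitely. The result is a simply connected flat surface $\cT$ with a straight base, the \emph{Cauchy surface}, and it comes with exploration data.

The \emph{inradius} of a disk is the largest distance from one of its points to its boundary.

\begin{theorem}\label{thm-criterion}
Let $P_n$ be random based disks with explorations. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
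\item their exploration data converge in law to those of $\cT$;
\item their inradii are tight.
\end{enumerate}
Then $\cT$ can almost surely be parametrized by $\D_+$ as above, and $\sigma_{P_n}\Longrightarrow\sigma_\cT$ locally uniformly on $\D_+\cup(-1,1)$.
\end{theorem}

\begin{proposition}\label{prop-identify}
The Cauchy surface $\cT$ has the law of the JT surface $\cS$.
\end{proposition}

\noindent\textbf{Proof strategy.}
We explore a disk by sending a beam of parallel rays from its whole base.

\smallskip\noindent\emph{Solving the model.}
The vertices hit by the beam form an excursion. This expresses the generating function of the children as a product over the directions in a half-plane. A second decomposition evaluates the product over all directions. It follows that the steps of the excursion are the ladder steps of the $\mu$-random walk (Proposition~\ref{prop-exact}), which explains the Cauchy limit.

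\smallskip\noindent\emph{Iterating the exploration.}
The children are not Boltzmann disks, since they are conditioned on the beam meeting no vertex inside them. We remove this conditioning in the limit by inverting a renewal equation (Lemma~\ref{lem-children}). Exact formulas for mean perimeters give tightness of the inradius.

\subsection{Related work}

\noindent\textbf{Conformal scaling limits.}
The closest work is \cite{ang}. From it we take the plan of combining a branching exploration with a tightness bound, and the use of Bloch's theorem to turn that bound into compactness. Cauchy excursions also appear there, in the lengths of parallel flow lines. The criterion of \cite[Theorem~1.3]{ang} assumes angles less than $2\pi$ and an exact Markov property along horizontal cuts; ours assumes neither.

We use results of \cite{ang} only to prove Proposition~\ref{prop-identify}. Its main theorem rests on a welding theorem from a companion paper, which was not public when \cite{ang} was posted. Theorem~\ref{thm-count}, and the convergence of all our models to the common limit $\cT$, do not depend on that input. Work of Budd and Curien on metric scaling limits is announced in \cite{ang}; we have not seen it.

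\medskip\noindent\textbf{Enumeration of flat disks.}
Budd \cite{budd} counted the subclass of rigid quadrangulations through a bijection with maps enumerated by Bousquet-M\'elou and Elvey Price \cite{bmep}. Lemma~\ref{lem-row} is modeled on his row-by-row exploration. We also recall an announcement by Budd, for which we have no written reference, that $n$ generic vectors with sum zero are the sides of exactly $(n-2)!$ flat disks, by a bijection with half-plane excursions. That statement suggested looking for a formula for general step laws. It does not cover lattice vectors, and we do not use it.

\medskip\noindent\textbf{Wiener--Hopf factorization.}
Cyclic shifts and convex minorants are classical tools of fluctuation theory \cite{spitzer}. Products over rays like \eqref{eq-product} are familiar from wall-crossing formulas \cite{gmw}. The substitution $t=ue^{\ell(u)}$ below is the Mahler-measure form of the mirror map in local mirror symmetry \cite{moy}.

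\subsection{Outline}

Section~\ref{sec-discrete} defines the beam exploration and computes the partition functions. Section~\ref{sec-count} proves Theorem~\ref{thm-count}. Section~\ref{sec-lattice} verifies the criterion for lattice disks and deduces Theorem~\ref{thm-main}. Section~\ref{sec-identify} proves Proposition~\ref{prop-identify}, and Section~\ref{sec-criterion} proves the criterion.

Throughout, $K$ is the largest length of a vector in the support of $\mu$, and $c,C$ are positive constants that may depend on $\mu$.

\section{Discrete beam exploration}\label{sec-discrete}

In Sections~\ref{sec-discrete}--\ref{sec-lattice} all disks have positive weight. A ray in a disk is followed until it first meets the boundary, which happens because $F$ is bounded. A \emph{chord} is a straight segment meeting the boundary exactly at its endpoints, and a \emph{diagonal} is a chord between two vertices.

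We often use the following observation. If no ray in a continuous parallel family ends at a vertex, then all of them end on the same side. If they start on a segment, they therefore sweep out a trapezoid, possibly degenerate to a triangle. Its closure embeds in the disk, by completeness.

\subsection{The beam decomposition}

For a unit vector $v$, use the coordinates $x(f)=\Re(i\bar vf)$ and $y(f)=\Re(\bar vf)$, in which $v$ points up. Put $H_v=\{f\in\Lambda:x(f)>0\}$. A disk with base in $H_v$ is \emph{$v$-clear} if it is trivial, or if no ray in direction $v$ from its open base ends at a vertex. A sequence $(f_1,\dots,f_k)$ in $H_v$ with sum $b$ is an \emph{excursion} if $f_1+\dots+f_j$ lies strictly above the line $\R b$ for $0<j<k$. At most one cyclic shift of a given sequence is an excursion.

\begin{lemma}\label{lem-beam}
The disks with base $b\in H_v$ are in weight-preserving bijection with the sequences $(P_1,\dots,P_k)$, $k\ge1$, of $v$-clear disks whose bases form an excursion with sum $b$. For $k=1$ the disk is $P_1$. For $k\ge2$ it is obtained by gluing the $P_j$ to the planar polygon between $b$ and the excursion.
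\end{lemma}

\begin{proof}
Suppose that $P$ is not clear. The rays from its open base have distinct abscissae, so finitely many of them end at vertices. List these vertices from left to right as $C_1,\dots,C_{k-1}$, and let $C_0,C_k$ be the endpoints of the base. The rays between $C_{j-1}$ and $C_j$ sweep out a trapezoid whose two vertical edges contain $C_{j-1}$ and $C_j$. The segment $C_{j-1}C_j$ is either a diagonal, or the top edge of this trapezoid and hence a whole side. In both cases the disk $P_j$ above it is clear. The rest of $P$ develops injectively onto the polygon under the excursion $C_0,\dots,C_k$.

Conversely, in a disk glued from such a sequence, the vertices hit by the beam are exactly the intermediate points of the excursion.
\end{proof}

The \emph{beam exploration} of a disk with base $b$ applies Lemma~\ref{lem-beam} with the $v\in\{\pm1,\pm i\}$ closest to $ib/|b|$, using a fixed rule for ties. The core is the planar polygon, and the children are the nontrivial $P_j$. If $k=1$, the core is undefined.

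\subsection{The first row}

Take a positive real base $b$, with endpoints $A,A'$. Call a $(-1)$-clear disk \emph{rising} and a $(+1)$-clear disk \emph{falling}. Their bases have positive and negative imaginary part, respectively.

Consider a rising and a falling disk whose bases sum to $b$. We can glue them to a triangle with base $b$. Similarly, consider a rising disk, an arbitrary disk with positive real base, and a falling disk, whose three bases sum to $b$. We can glue them to a trapezoid with base $b$.

\begin{lemma}\label{lem-row}
For each nontrivial disk $P$ with base $b$, there is an $r\ge1$ such that $P$ arises from exactly $r$ such pairs and exactly $r-1$ such triples.
\end{lemma}

\begin{proof}
At small positive heights, the horizontal chords passing just above the midpoint of the base end in the interiors of two fixed sides. Raise the chord until the first height $h$ at which its limiting position contains a vertex. The chords sweep out a trapezoid $\Theta$ whose bottom edge contains the base. Let $r\ge1$ be the number of vertices on its closed top edge.

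If $C$ is one of them, then each of $AC$ and $CA'$ is a diagonal or a side. The disks behind them are rising and falling, because their horizontal rays end on the lateral edges of $\Theta$. Conversely, suppose that $P$ is glued from a pair along a triangle with apex $C$. No horizontal chord through the interior of this triangle ends at a vertex. So $C$ has height $h$ and lies on the top edge of $\Theta$. This gives $r$ pairs.

The segment between consecutive vertices on the top edge is a diagonal or a side. Indeed, any side meeting its interior must be horizontal, and so must equal it. Hence two consecutive vertices give a triple. The argument used for pairs shows that every triple arises in this way.
\end{proof}

\subsection{The partition function}

We identify a function $g$ on $\Lambda$ with the series $\sum_fg(f)z^f$, so that products are convolutions. We write $\hat\mu$ for the series of $\mu$, and $g|_E$ for the part of $g$ supported on $E$. By Lemma~\ref{lem-row} and induction, there are finitely many based disks with a given number of sides. Our generating functions are therefore power series in $t$ whose coefficients are Laurent polynomials.

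Let $D_{v,t}(f)$ be the total $w_t$-weight of the $v$-clear disks with base $f$. Define $u=u(t)$, $q=q(t)$, $G$ and $L_t$ by
\[
t=ue^{\ell(u)},\qquad q=\frac tu,\qquad G(u)=\sum_{n\ge0}p_n(0)u^n,\qquad
L_t(f)=\sum_{n\ge1}\frac{p_n(f)}nu^n\quad(f\ne0).
\]
Then $d\log t/d\log u=G$, and $u$ is an analytic increasing bijection from $[0,t_*)$ to $[0,1)$. The letter $\rho$ denotes an open ray from $0$ containing lattice points.

\begin{proposition}\label{prop-exact}
As formal series in $t$,
\begin{equation}\label{eq-exact}
\prod_\rho(1-Z_t|_\rho)=q-t\hat\mu,\qquad
1-Z_t|_\rho=\exp(-L_t|_\rho),\qquad
1-D_{v,t}=\exp(-L_t|_{H_v}).
\end{equation}
The series $D_{v,t}(f)$, $Z_t(f)$, $L_t(f)$ have nonnegative coefficients, which increase in this order, and they converge at $t_*$. At $t_*$, the function $D_v$ is the law of the position at which the $\mu$-random walk first enters $H_v$.
\end{proposition}

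\begin{proof}
Every finite sequence in $H_v$ can be cut in exactly one way into excursions whose sums have nondecreasing slopes: cut wherever the partial sums touch their convex minorant. By Lemma~\ref{lem-beam},
\begin{equation}\label{eq-product}
(1-D_{v,t})^{-1}=\prod_{\rho\subset\{x>0\}}(1-Z_t|_\rho)^{-1}.
\end{equation}

Let $\Pi$ be the product in \eqref{eq-exact}. Fix $\rho$ and rotate it to the positive real axis. Put $a_\pm=1-Z_t|_{\pm\rho}$, and let $D_\uparrow,D_\downarrow$ be the series of rising and falling disks. Set $Y=(D_\uparrow D_\downarrow)|_\R$. By \eqref{eq-product}, $\Pi=a_-a_+(1-D_\uparrow)(1-D_\downarrow)$, so
\[
\Pi|_\R=a_-\,a_+(1+Y).
\]
Lemma~\ref{lem-row} says that $(Z_t-t\hat\mu)|_\rho=(a_+Y)|_\rho$. Equivalently, $(a_+(1+Y))|_\rho=-t\hat\mu|_\rho$. This is supported on the primitive vector of $\rho$, so multiplication by $a_-$ does not change the part on $\rho$. Hence $\Pi|_\rho=-t\hat\mu|_\rho$.

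Since $\rho$ was arbitrary, $\Pi=\tilde q-t\hat\mu$ for a scalar series $\tilde q=1+O(t)$. Taking logarithms,
\[
\sum_\rho\log(1-Z_t|_\rho)=\log\tilde q-\sum_{n\ge1}\frac{(t/\tilde q)^n}n\hat\mu^n.
\]
The coefficient of $z^0$ gives $\log\tilde q=\ell(t/\tilde q)$, so $\tilde q=q$. The part on $\rho$ gives the second identity in \eqref{eq-exact}, and \eqref{eq-product} gives the third. The comparison of coefficients follows from $L_t|_\rho=\sum_k(Z_t|_\rho)^k/k$.

The function $L_t(f)$ is analytic along $[0,t_*)$, and is bounded there because $p_n\le C/n$. By Pringsheim's theorem, its Taylor series converges to it on $[0,t_*]$.

Finally, let $(S_n)$ be the $\mu$-walk and $\tau$ its first entrance time into $H_v$, which is finite almost surely. Telescoping gives
\[
(1-u\hat\mu)\sum_{n\ge0}\E[u^nz^{S_n};n<\tau]=1-\E[u^\tau z^{S_\tau}].
\]
Take logarithms and keep the part on $H_v$. This yields the Spitzer--Baxter identity $1-\E[u^\tau z^{S_\tau}]=\exp(-L_t|_{H_v})$. Hence $D_{v,t}(f)=\E[u^\tau;S_\tau=f]$, and we let $t\uparrow t_*$.
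\end{proof}

In particular, $D_v$ is a probability measure on the strip $\{0<x\le K\}$. Write $L(\rho)=\sum_{f\in\rho}L(f)$.

\begin{lemma}\label{lem-asymp}
Fix $\lambda\ge0$. Let $|b|\to\infty$, let $\rho$ be the ray through $b$, and choose $t$ so that $u=e^{-\lambda/|b|^2}$. Then
\[
L_t(b)\sim\frac{|\Lambda|}{\pi|b|^2}\,\E\bigl[e^{-\lambda/(2\nu\cE)}\bigr],
\qquad Z_t(b)\sim e^{-L(\rho)}L_t(b).
\]
Moreover $L(\rho)\le C|p|^{-2}$, where $p$ is the primitive vector of $\rho$.
\end{lemma}

\begin{proof}
We use the local limit theorem and the Gaussian bound $p_n(b)\le Cn^{-1}e^{-c|b|^2/n}$. Periodicity averages out in the sum over $n$, and we get
\[
|b|^2L_t(b)\to\kappa\int_0^\infty s^{-2}e^{-\lambda s-1/(2\nu s)}\,ds.
\]
This is the first formula. Its case $\lambda=0$ gives the bound on $L(\rho)$.

By \eqref{eq-exact}, $Z_t(b)=\sum_{k\ge1}(-1)^{k-1}(L_t|_\rho)^{*k}(b)/k!$. Among $k$ vectors with sum $b$, the longest has length at least $|b|/k$, so its factor in the convolution is at most $Ck^2|b|^{-2}$. If $|p|\to\infty$, the terms with $k\ge2$ are therefore negligible, and $L(\rho)\to0$. If $\rho$ is fixed, dominated convergence over the other $k-1$ vectors gives $(L_t|_\rho)^{*k}(b)/L_t(b)\to kL(\rho)^{k-1}$, and the same bound lets us sum over $k$. Every sequence of bases has a subsequence of one of these two kinds.
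\end{proof}

\begin{lemma}\label{lem-mean}
For large $|b|$ we have $\E N(P_b)\le C|b|^2$. On the other hand, a $v$-clear disk with base $f$, sampled with law $w/D_v(f)$, satisfies $\E N\ge c|f|^2$.
\end{lemma}

\begin{proof}
Let $T_f$ be the hitting time of $f$ by the $\mu$-walk. By recurrence,
\[
t\partial_tL_t(f)=\frac1{G(u)}\sum_np_n(f)u^n=\E[u^{T_f}]\uparrow1\qquad\text{as }t\uparrow t_*.
\]
The comparison of coefficients gives $t\partial_tZ_t(b)\le1$. Hence $\E N(P_b)\le1/Z(b)\le C|b|^2$.

Differentiating \eqref{eq-exact} gives $t\partial_tD_{v,t}=(1-D_{v,t})\,(t\partial_tL_t)|_{H_v}$. At $t_*$, the value of this function at $f$ is therefore $D_v(\{x\ge x(f)\})$. Let $s$ maximize $x$ on the support of $\mu$. Since $D_v$ is the law of $S_\tau$, we have $x(f)\le x(s)$ and $D_v(s)\ge\mu(s)$. So $\E N\ge\mu(s)/D_v(f)\ge\mu(s)/L(f)\ge c|f|^2$.
\end{proof}

\section{Enumeration by perimeter}\label{sec-count}

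\begin{proof}[Proof of Theorem~\ref{thm-count}\textup{(a)}]
Put $\Phi=\sum_n\Phi_nt^n$. An automorphism of a disk has finite order, so it fixes an interior point; since it preserves directions, it is the identity. Thus $t\Phi'$ counts disks with a marked side. A marked side $s$ is a base $-s$, and $Z_t(-s)=L_t(-s)$ because $s$ is primitive. Removing the trivial disks gives
\[
\Phi'=\sum_s\mu(s)\bigl(L_t(-s)-t\mu(-s)\bigr)=\sum_{n\ge1}\frac{p_{n+1}(0)}nu^n-p_2(0)t.
\]
We have $u'=u/(tG)$ and $p_1(0)=0$. Differentiating once more, we find
\begin{equation}\label{eq-q}
t\Phi''+p_2(0)t=\frac{G-1}{uG}=q',\qquad q-tq'=\frac qG.
\end{equation}
So $(n-1)\Phi_n=[t^n]q=[t^{n-1}]u^{-1}$ for $n\ge3$. Lagrange inversion for $u=te^{-\ell(u)}$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-count}\textup{(b)}]
By \eqref{eq-q}, the series $q$ has nonnegative coefficients, and $q'\to1$ as $t\uparrow t_*$. By Pringsheim's theorem, $q$ and $q'$ are continuous on $|t|\le t_*$.

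\smallskip\noindent\textbf{Step 1: Locating the singularities.}
Regard $z$ as a character of $\Lambda$, and take $v$ parallel to no nonzero lattice vector. For $|t|\le t_*$,
\[
q-t\hat\mu(z)=(1-D_{v,t}(z))(1-D_{-v,t}(z)),\qquad |D_{\pm v,t}(z)|\le|t|/t_*.
\]
Suppose that a factor, say the first, vanishes at $t=\omega t_*$. Then $|\omega|=1$, and $\omega^{N(P)}z^{b(P)}=1$ for every $v$-clear $P$. By Lemma~\ref{lem-beam}, the same holds for every $P$ with base in $H_v$. A disk with $n$ sides has a side $-s$ with $s\in H_v$. Taking this side as the base and comparing with the trivial disk with side $s$, we get $\omega^{n-2}=1$. Parallelograms force $\omega=\pm1$. If $\omega=-1$, then $\Phi$ is even, hence so are $q$ and $\ell$, and $d=2$.

It follows that $g(t,q)=\int(q-t\hat\mu(z))^{-1}dz$, with $dz$ the Haar probability measure, is analytic near $(t,q(t))$ whenever $|t|\le t_*$ and $t^d\ne t_*^d$. Near $t=0$, \eqref{eq-q} reads $(q-tq')g=1$. This identity extends to all such $t$, so $g\ne0$ there. Hence $q$ solves the regular equation $q'=(q-1/g)/t$, and continues analytically across every point of $|t|=t_*$ with $t^d\ne t_*^d$.

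\smallskip\noindent\textbf{Step 2: The singularity at $t_*$.}
The real function $1-\hat\mu$ has a unique zero, which is a nondegenerate minimum. By the analytic Morse lemma, its law under $dz$ has an analytic density on some $[0,\varepsilon]$, with value $\kappa$ at $0$. Write $u=e^{-\theta}$ and $t=t_*e^{-\delta}$. Since $G=\int(1-u\hat\mu)^{-1}dz$, we obtain
\[
G=\alpha(\theta)\log\frac1\theta+\beta(\theta),\qquad
\delta=\int_0^\theta G=\theta\Bigl(\alpha_1(\theta)\log\frac1\theta+\beta_1(\theta)\Bigr),
\]
where the four coefficient functions are analytic at $0$ and $\alpha(0)=\alpha_1(0)=\kappa$.

Let $\Re\log\theta\to-\infty$ with $|\Im\log\theta|<2\pi$. Then $\log\delta=\log\theta+\log(-\kappa\log\theta)+o(1)$, and its derivative in $\log\theta$ is $1+o(1)$. This map is therefore injective on a half-strip, and its image contains a half-strip with $|\Im\log\delta|<\pi$. So $\theta$, and with it $q=te^\theta$, continues to a neighborhood of $t_*$ slit along $[t_*,\infty)$.

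In this neighborhood, $\delta\sim\theta G$, $G\sim\kappa\log(1/\delta)$, and $dG/dt\sim\kappa/(t\theta G)$. Differentiating $q-tq'=q/G$ gives
\[
tq''\sim\frac{\kappa}{\theta G^3}\sim\frac1{\kappa\,\delta\log^2(1/\delta)}.
\]
If $d=2$, then $q$ is even, and $-t_*$ contributes equally. The transfer theorem \cite[Chapter~VI]{fs} gives $[t^{n-1}]\,tq''\sim d\,t_*^{1-n}/(\kappa\log^2n)$. This coefficient equals $n(n-1)^2\Phi_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-count}\textup{(c)}]
For any step law, the local limit theorem gives $G(e^{-\theta})\sim\kappa\log(1/\theta)$ as $\theta\downarrow0$. So for $\theta=\lambda/|b|^2$ we have $\delta\sim2\kappa\lambda|b|^{-2}\log|b|$. By Lemma~\ref{lem-asymp},
\[
\E[e^{-\delta N(P_b)}]=Z_t(b)/Z(b)\to\E[e^{-\lambda/(2\nu\cE)}].
\]
The claim follows because $4\kappa\nu=2|\Lambda|/\pi$.
\end{proof}

\section{Convergence of Boltzmann lattice disks}\label{sec-lattice}

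For $\beta\in\C\setminus\{0\}$, let $\beta\cT$ be the Cauchy surface rotated and scaled to have base $\beta$.

\begin{proposition}\label{prop-data}
Let $k\ge0$. Suppose that $B\to\infty$ and $b/B\to\beta\in(\R\cup i\R)\setminus\{0\}$. Then the beam exploration satisfies $X_k(P_b)/B\Longrightarrow X_k(\beta\cT)$.
\end{proposition}

\begin{proposition}\label{prop-inradius}
For large $|b|$ and all $R\ge|b|+4K$, the probability that $P_b$ has inradius at least $R$ is at most $C|b|^2/R^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-main} given Theorem~\ref{thm-criterion} and Proposition~\ref{prop-identify}]
It suffices to consider sequences along which $b/|b|$ converges. A rotated step law is a step law, so we may assume that the limit is $1$. The two propositions above verify (i) and (ii) for $P_b$ scaled by $1/|b|$. Hence $\sigma_{P_b}-\log|b|\Longrightarrow\sigma_\cT$, which has the law of $\sigma_\cS$.
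\end{proof}

In proving Proposition~\ref{prop-data}, we may take $\beta=1$ by scaling and rotating through a multiple of $\pi/2$. Then $v=i$, and $x,y$ are the real and imaginary parts. Write
\[
D=D_i,\qquad m=\sum_fx(f)D(f),\qquad U=\sum_{j\ge0}D^{*j}.
\]

\subsection{Convergence of the first outline}

For a sequence $\mathbf f$ in $H_i$ with sum $b$, define its \emph{profile} by
\[
Y_{\mathbf f}(s)=\frac1{x(b)}\sum_jy(f_j)\,\mathbf 1\{x(f_1+\dots+f_j)\le s\,x(b)\},\qquad 0\le s\le1.
\]
By Lemma~\ref{lem-beam}, the excursion of $P_b$ has law $\prod_jD(f_j)/Z(b)$.

\begin{lemma}\label{lem-outline}
If $b/B\to1$, the profile of this excursion converges in law to the Cauchy excursion in the Skorokhod $J_1$ topology. Also, if $f/B\to x+iy$ with $x>0$, then
\begin{equation}\label{eq-U}
B\,U(f)\to\frac{|\Lambda|}m\,\frac{x}{\pi(x^2+y^2)}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: The unconditioned walk.}
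Let $\hat D(\lambda,\xi)=\sum_fD(f)e^{-\lambda x(f)+i\xi y(f)}$ for $\lambda>0$. By \eqref{eq-exact} and Lemma~\ref{lem-asymp},
\begin{align*}
\log\frac{1-\hat D(\lambda/B,\xi/B)}{1-\hat D(\lambda/B,0)}
&=\sum_{f\in H_i}L(f)e^{-\lambda x(f)/B}\bigl(1-e^{i\xi y(f)/B}\bigr)\\
&\to\int_0^\infty\!\!\int_\R\frac{e^{-\lambda x}(1-e^{i\xi y})}{\pi(x^2+y^2)}\,dy\,dx=\log\frac{\lambda+|\xi|}\lambda.
\end{align*}
Here the terms with $|f|/B\notin[\varepsilon,1/\varepsilon]$ contribute $O(\varepsilon)$, and the others form a Riemann sum. Since $1-\hat D(\lambda/B,0)\sim m\lambda/B$, we get $B(1-\hat D(\lambda/B,\xi/B))\to m(\lambda+|\xi|)$. So the $D$-walk at time $\lfloor Bs/m\rfloor$, divided by $B$, converges as a process to $s+iC_s$, where $(C_s)$ is a standard Cauchy process.

\smallskip\noindent\textbf{Step 2: Bridges.}
The increments of $x$ are bounded. By Hoeffding's inequality, the terms of $U(f)$ with $|jm/x(f)-1|>\varepsilon$ have a sum that is exponentially small in $x(f)$. Comparing with $L=\sum_jD^{*j}/j$ gives $U(f)\sim x(f)L(f)/m$, which is \eqref{eq-U}. For the same reason, the two laws
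\[
\frac1{U(b)}\prod_{j\le k}D(f_j)\qquad\text{and}\qquad\frac1{kL(b)}\prod_{j\le k}D(f_j)
\]
on sequences with sum $b$ are at total variation distance $o(1)$.

Under the first law, stop the walk when $x$ first exceeds $s\,x(b)$, for a fixed $s<1$, and let $S$ be its position. The stopped path has density $U(b-S)/U(b)$ with respect to the unconditioned one. By \eqref{eq-U}, this density converges jointly with the path to the corresponding density of the Cauchy bridge. Both have mean one, so Scheff\'e's lemma gives convergence of the profile on $[0,s]$. Reversing the order of the steps controls $[s,1]$. Thus, under either law, the profile converges to the Cauchy bridge.

\smallskip\noindent\textbf{Step 3: Excursions.}
Use the second law, and shift the sequence cyclically to start at a lowest point relative to the line $\R b$. The slope of this line tends to zero, and the Cauchy bridge is continuous at its unique minimum. So the shifted profile converges to the Cauchy excursion. It remains to deal with ties for the lowest point.

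The shifted sequence equals a given excursion with probability $\prod_jD(f_j)/L(b)$. If the primitive vector $p$ in the direction of $b$ tends to infinity, then $Z(b)/L(b)\to1$, and we are done. Otherwise we may assume that $b=np$ lies on a fixed ray $\rho$.

Put $A=\sum_{r\ge0}(Z|_\rho)^{*r}$, which has mass $e^{L(\rho)}$. The lowest points cut the cyclic sequence into excursions. For $j<n/2$, one of them has sum $(n-j)p$ with probability
\[
\frac{A(jp)\,Z((n-j)p)}{L(np)}\longrightarrow A(jp)e^{-L(\rho)}.
\]
These limits sum to one. Given $j$, the long excursion is distributed as that of $P_{(n-j)p}$. The rest has a law that does not depend on $n$, so it disappears under scaling.

Fix a bounded continuous functional. Let $\epsilon_n$ be its mean for the profile of $P_{np}$, minus its mean for the Cauchy excursion; set $\epsilon_n=0$ if $Z(np)=0$ or $n\le0$. We have shown that $\sum_jA(jp)\epsilon_{n-j}\to0$. Convolving with the summable sequence $1-Z|_\rho$, which is the inverse of $A$, gives $\epsilon_n\to0$.
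\end{proof}

All steps have $x(f_j)\le K$, and the jumps of the Cauchy excursion have distinct sizes. So Lemma~\ref{lem-outline} gives convergence of the outline jointly with its $j$th longest segment for every $j$. This is the case $k=1$ of Proposition~\ref{prop-data}.

\subsection{Conditional law of a child}

Let $\psi$ be a bounded Lipschitz function of depth-$k$ data, and put $\bar\psi(y)=\E\psi(X_k(iy\cT))$. Let $\chi\ge0$ be continuous with compact support in $(0,\infty)$. Let $\Sigma=\{f\in\Lambda:0<x(f)\le K\}$. For a disk $P$ with base $f\in\Sigma$, define
\[
\varphi_B(P)=\chi(|f|/B)\bigl(\psi(X_k(P)/B)-\bar\psi(y(f)/B)\bigr),\qquad
\Delta_B(f)=B^2\sum_{\substack{P\ i\text{-clear}\\ b(P)=f}}w(P)\varphi_B(P),
\]
and set $\Delta_B=0$ off $\Sigma$. These bases are nearly vertical. Thus $X_k(P)$ is computed with a horizontal beam, while clearness refers to the thin vertical beam.

\begin{lemma}\label{lem-children}
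If Proposition~\ref{prop-data} holds at depth $k\ge1$, then $\sup_f|\Delta_B(f)|\to0$ as $B\to\infty$.
\end{lemma}

\begin{proof}
The functions $\Delta_B$ are uniformly bounded, because $D(f)\le C|f|^{-2}$. We have $\Delta_B=(1-D)*U*\Delta_B$, and $U*\Delta_B$ vanishes on $\{x\le0\}$. Hence $\sup|\Delta_B|\le2\sup_\Sigma|U*\Delta_B|$. It suffices to show that $U*\Delta_B(b)\to0$ along any sequence $b=b_B\in\Sigma$.

The measure $U$ is finite on $\{x<K\}$. This settles the cases $|b|/B\to0$ and $|b|/B\to\infty$, in which only distant points of its support contribute. So assume that $b/B\to iy\ne0$.

\smallskip\noindent\textbf{Step 1: Isolating one long step.}
Let $\mathbf R$ range over the sequences of $r\ge0$ clear disks whose bases have a sum $b(\mathbf R)$ with $x(b(\mathbf R))<K$. The time taken by the $D$-walk to reach $\{x\ge K\}$ has an exponential tail, so $\sum_{\mathbf R}(r+1)^2w(\mathbf R)<\infty$.

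Apply Lemma~\ref{lem-beam} with $v=i$ to a disk $P'$ with base $b$. Read the resulting sequence cyclically, starting at its first disk $P$ of maximal base length. This gives a pair $(P,\mathbf R)$ which determines $P'$; we write $P'=P\oplus\mathbf R$. Since $|b(P)|\ge|b|/(r+1)$, the disks $P'$ with a given $\mathbf R$ have total weight at most $C(r+1)^2w(\mathbf R)|b|^{-2}$.

For fixed $\mathbf R$ and large $B$, every clear $P$ with base $b-b(\mathbf R)$ occurs. Indeed, the partial sums of $\mathbf R$ have distinct abscissae, and the direction of $b$ tends to the vertical. So no two of them differ by a vector parallel to $b$, and some cyclic shift is an excursion.

\smallskip\noindent\textbf{Step 2: Comparing $P$ and $P\oplus\mathbf R$.}
Fix $\mathbf R$, and give each of these $P$ the mass $B^2w(P)$. This measure is at most a constant times $\Q_{b-b(\mathbf R)}$. Its image under $P\mapsto P\oplus\mathbf R$ is at most a constant times $\Q_b$.

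Outside a bounded range of heights at each end, a horizontal ray from the base of $P\oplus\mathbf R$ crosses the thin planar polygon of Lemma~\ref{lem-beam} and continues as a ray from the base of $P$. So, up to a bounded translation, the two horizontal beam decompositions have the same outline and the same children, except for initial and final arcs of bounded vertical extent.

The Cauchy excursion tends to zero at both ends. By Lemma~\ref{lem-outline} and the two dominations, these arcs have diameter $o(B)$ outside a set of mass $o(1)$. Likewise, for each fixed $j$, the $j$ largest children are common to the two disks outside a set of mass $o(1)$. Therefore
\[
B^2\sum_Pw(P)\,\bigl|\varphi_B(P\oplus\mathbf R)-\varphi_B(P)\bigr|\to0.
\]

\smallskip\noindent\textbf{Step 3: Conclusion.}
By Step 1, we may sum over $\mathbf R$ using dominated convergence. This gives
\[
U*\Delta_B(b)=\sum_{\mathbf R}w(\mathbf R)\Delta_B(b-b(\mathbf R))=B^2Z(b)\,\E\varphi_B(P_b)+o(1).
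\]
The right side tends to zero by Proposition~\ref{prop-data} at depth $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-data}]
The case $k=0$ is trivial, and $k=1$ was proved above. Assume the result at depth $k\ge1$ for all step laws, and let $b/B\to1$. Given the excursion $\mathbf f$ of $P_b$, the disks $P_j$ are independent clear disks with laws $w/D(f_j)$.

An excursion with a marked step is determined by its cyclic shift starting at that step. So the mean number of $j$ with $f_j=f$ is at most $D(f)U(b-f)/Z(b)$. By \eqref{eq-U}, this is at most $C_\chi BD(f)$ when $\chi(|f|/B)\ne0$. There are $O(B)$ such points $f$ in $\Sigma$. Hence
\[
\E\sum_j\chi(|f_j|/B)\,\Bigl|\E\bigl[\psi(X_k(P_j)/B)\mid\mathbf f\bigr]-\bar\psi(y(f_j)/B)\Bigr|
\le C'_\chi\sup|\Delta_B|\to0.
\]
Combine this with conditional independence and the case $k=1$. It follows that the outline and the depth-$k$ data of any fixed number of largest children converge jointly. In the limit, these children are conditionally independent Cauchy surfaces. This is the result at depth $k+1$.
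\end{proof}

\subsection{The inradius}

\begin{proof}[Proof of Proposition~\ref{prop-inradius}]
Rotate so that no nonzero lattice vector is vertical. Call a diagonal \emph{free} if no vertical ray from its interior, upward or downward, ends at a vertex.

\smallskip\noindent\textbf{Step 1: A large ball forces a long free diagonal.}
If the inradius is at least $R$, the interior contains an axis-parallel square of side $R$. Its range of abscissae contains an open interval of length $2K$ that avoids the abscissae of the base. Consider the vertical chords through the square over this interval. At least one has a vertex as its upper end, since otherwise they would all end on a single side longer than $K$. Similarly, at least one has a vertex as its lower end. None has vertices at both ends.

Among the finitely many of these chords that end at a vertex, choose two consecutive ones of opposite types. The segment joining their two vertices crosses the trapezoid between them. It is a free diagonal of length at least $R$.

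\smallskip\noindent\textbf{Step 2: Stopping at free diagonals.}
Cut the disk along all vertical chords that end at a vertex. The vertical chords through a free diagonal $\gamma$ fill one cell of this decomposition. Each vertical edge of that cell contains only one vertex, which is an endpoint of $\gamma$. Hence distinct free diagonals lie in distinct cells, and in particular they do not cross.

The part behind $\gamma$, as seen from the base, is a clear disk. Replace it by any other nontrivial clear disk with the same base. Then $\gamma$ remains free. The set of free diagonals in front of $\gamma$ is unchanged, because their cells do not meet $\gamma$.

Call a free diagonal of length at least $R$ \emph{first} if no other such diagonal separates it from the base. Fix the part in front of a first diagonal with vector $f$. Since $|f|>K$, no disk with base $f$ is trivial, so the part behind ranges over all clear disks with base $f$. The parts behind distinct first diagonals have no side in common. Summing over the possible front parts and using both bounds of Lemma~\ref{lem-mean}, we obtain
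\[
C|b|^2\ge\E N(P_b)\ge cR^2\,\E[\text{number of first diagonals}].
\]
Together with Step 1, this proves the claim.
\end{proof}

\section{Identification with JT gravity}\label{sec-identify}

We now apply the criterion to the model of \cite{ang}. Its disks have all angles in $\{\pi/2,3\pi/2\}$, with angle $\pi/2$ at both ends of the base. They carry Lebesgue measure on the positions of their sides, with a factor $(4\pi)^{-1/2}$ per corner and a factor $e^{-l/2}$ for each side of length $l$ other than the base. Let $Z^\square(B)$ be the total mass at base length $B$, and let $\cS_B$ have the normalized law. Put
\[
M(ds)=Z^\square(s)\,ds+\frac1{4\pi}\delta_0(ds),\qquad \mathsf k(a)=\int_{[0,a]}e^{-(a-s)/2}M(ds).
\]
We use three results of \cite{ang}.
\begin{enumerate}[label=(R\arabic*)]
\item (Theorem 1.1.) $\sigma_{\cS_B}-\log B\Longrightarrow\sigma_\cS$, locally uniformly on $\D_+\cup(-1,1)$.
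\item (Lemma 2.1 and (6.2).) $Z^\square(a)\asymp\mathsf k(a)\asymp(1+a)^{-2}$, $\int_0^\infty\mathsf k=1/4$, and $\mathsf k(a)\sim1/(\pi a^2)$ as $a\to\infty$.
\item (Lemma 6.3.) The maximal length of a horizontal chord of $\cS_B$, divided by $B$, is tight as $B\to\infty$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop-identify}]
By (R1) and Theorem~\ref{thm-criterion}, it suffices to verify (i) and (ii) for $\cS_B$ scaled by $1/B$. Condition (ii) follows from (R3).

Take as the core the closure of the union of the vertical rays from the base. It is the region under a step function with heights $y_1,\dots,y_{n-1}>0$. Put $y_0=y_n=0$, so that there are $n$ jumps, of which $n-2$ are at interior abscissae. Almost everywhere, each jump segment consists of a vertical side at the bottom, followed by a possibly empty chord. This chord is the base of a child in the same class of disks.

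A jump without a child accounts for two corners. A jump with a child accounts, together with that child, for as many corners as the child has. The horizontal parts of the outline have total length $B$. Finally, the positions of the sides are unimodular linear functions of the heights $y_j$, the interior abscissae, the base lengths of the children, and the remaining coordinates of the children. So both the weight and the Lebesgue measure factorize. The step function has weight
\begin{equation}\label{eq-rect}
e^{-B/2}\prod_{j=1}^n\mathsf k(|y_j-y_{j-1}|).
\end{equation}
Given the step function, the children are independent. At a jump of size $a$, the base length $s$ has law $e^{-(a-s)/2}M(ds)/\mathsf k(a)$ on $[0,a]$, and the child is a copy of $\cS_s$. By (R2), the difference $a-s$ is tight, uniformly in $a$.

Let $g(y)=2\mathsf k(|y|)$. By (R2), this is a bounded symmetric probability density, and a sum of $n$ independent steps with density $g$, divided by $2n$, converges to a standard Cauchy variable. Since $g$ is bounded, the densities converge uniformly \cite[Theorem~4.3.1]{il}.

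Almost every bridge has exactly one cyclic shift that stays positive. So \eqref{eq-rect} gives $n$ a law proportional to
\[
e^{-B/2}\frac{(B/2)^{n-2}}{(n-2)!}\,\frac{g^{*n}(0)}n.
\]
The last factor is of order $n^{-2}$, so $2n/B\to1$ in probability. Given $n$, the heights are a $g$-bridge shifted at its minimum, and the interior abscissae are independent uniform order statistics. The density argument in Step 2 of Lemma~\ref{lem-outline} shows that the rescaled bridge converges to the Cauchy bridge. Hence the rescaled outline and the bases of the largest children converge to those of $\cT$. Induction on the depth proves (i).
\end{proof}

\section{Proof of the convergence criterion}\label{sec-criterion}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
By passing to subsequences and using Skorokhod's representation theorem, we may assume that the data converge and the inradii are bounded, almost surely. The rest of the argument is deterministic.

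Apply similarities tending to the identity, so that each $P_n$ has base $[0,1]$. Double $P_n$ across its open base and uniformize the double by $\D$. The developing map $F_n:\D\to\C$ then satisfies $F_n(0)=1/2$, $F_n'(0)>0$, and $\sigma_{P_n}=\log|F_n'|$. Let $\cT'$ be the double of $\cT$, with developing map $F$.

\smallskip\noindent\textbf{Step 1: Compactness.}
We argue as in \cite[Proposition~7.2]{ang}. A Euclidean ball in the double contains a ball of half its radius on one side of the base. By Bloch's theorem, $(1-|z|^2)|F_n'(z)|$ is therefore at most a constant times the inradius of $P_n$. So $(F_n)$ is a normal family. Let $F_*$ be a subsequential limit.

\smallskip\noindent\textbf{Step 2: Embedding $\cT'$ in the limit.}
A compact subset of $\cT'$ is covered by compact subsets of finitely many open cores, together with thin rectangles around compact parts of finitely many open gluing segments. Since the outlines are simple, we can choose the rectangles so thin that the following holds for each core. The rectangles adjacent to it have disjoint developed images, and the closure of each meets the boundary of the core only in its own open gluing segment.

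For large $n$, convergence of the outlines places the compact sets inside the corresponding cores of $P_n$. It also shows that each rectangle is split by the corresponding chord into two parts, lying in the two adjacent cores. This defines a map into the double of $P_n$ that commutes with the developing maps. The map is injective. Indeed, two points with the same image lie in the union of one core and its adjacent rectangles, and $F$ is injective on that union.

We obtain injective holomorphic maps $\phi_n$ into $\D$, defined on an exhaustion of $\cT'$, with $F_n\circ\phi_n=F$. They commute with reflection and send the midpoint of the base to $0$. Along a subsequence, they converge to a map $\phi:\cT'\to\D$ with $F_*\circ\phi=F$. In particular, $\phi$ and $F_*$ are nonconstant. By Hurwitz's theorem, $\phi$ is injective and $F_*'$ has no zeros.

\smallskip\noindent\textbf{Step 3: The outlines remain boundary.}
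Regard a core $\Omega_a$ of $\cT$ as a planar domain. Let $\zeta\in\partial\Omega_a$ lie neither in its open base nor in an open jump segment, and let $\zeta_j\in\Omega_a$ tend to $\zeta$. We claim that $|\phi(\zeta_j)|\to1$.

In the corresponding core of $P_n$, move straight from $\zeta_j$ to a nearest boundary point of that core. This takes length at most $|\zeta_j-\zeta|+o(1)$. If that point lies on the base of the core or of one of its children, continue along this segment to its nearer endpoint. We have then reached the boundary of the double of $P_n$.

Fix $\varepsilon>0$. For large $n$, all but a fixed finite number of these segments are shorter than $\varepsilon$, because the children are ordered by base length. Each of the others converges to a segment that either misses $\zeta$ or has $\zeta$ as an endpoint. So for large $j$, and then large $n$, the whole path has length at most $2\varepsilon$.

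On the other hand, $|F_n'|\to|F_*'|>0$ locally uniformly. So the distance from a fixed compact set to $\partial\D$, in the metric $|F_n'||dz|$, is bounded below uniformly in $n$. This proves the claim. The same holds in the mirror half.

\smallskip\noindent\textbf{Step 4: Surjectivity.}
Consider a compact path in $\D$ that starts in $\phi(\cT')$ and is mapped by $F_*$ bijectively onto a horizontal or vertical segment. By Step 3, it can leave a core only by crossing an open gluing segment at a right angle. If it runs along such a segment, it cannot reach an endpoint.

Once the path enters a core through its base, it is parallel to all the jump segments of that core, and so stays there. If it enters through a jump segment, it is parallel to the base, and can leave only into a child. So it makes at most two crossings and remains in $\phi(\cT')$. Any two points of $\D$ are joined by finitely many such paths. Hence $\phi(\cT')=\D$.

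Thus $\phi$ is the unique uniformization of $\cT'$ that sends the midpoint of the base to $0$ and the direction of the base to the positive direction. It maps $\cT$ onto $\D_+$, and $F_*=F\circ\phi^{-1}$ does not depend on the subsequence. Therefore $\log|F_n'|\to\log|F_*'|=\sigma_\cT$ locally uniformly.
\end{proof}

\end{document}
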